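\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\begin{document}
\title[Exactly prescribed growth]{Groups with exactly prescribed growth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F69}
\begin{abstract}
We show that for every large real $\omega$ there is a polynomial $P$
such that every integer sequence $P(n)\omega^n+O(\omega^n)$ is
eventually equal to the growth function of a finitely generated group.
We deduce that the growth series of a group can be rational without
being $\N$-rational.
\end{abstract}
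\maketitle

\section{Introduction}
Fix a group $G$ together with a finite generating set. Write
$\beta_G(n)$ for the number of elements of length at most $n$, and
$\sigma_G(n)$ for the number of length exactly $n$. We call $\beta_G$
the \emph{growth function} and $\Sigma_G(t)=\sum_n\sigma_G(n)t^n$ the
\emph{growth series}. A basic problem is to determine which functions
and series arise in this way; see \cite{GH} for a survey.

Much is known if functions are compared only up to rescaling.
Bartholdi and Erschler realized a wide range of intermediate growth
types in \cite{BE}, and Bell and Zelmanov solved the corresponding
problem for semigroups in \cite{BZ}. Erschler showed in \cite{E},
using small cancellation, that there is a continuum of exponential
growth rates. These results do not prescribe the individual numbers
$\beta_G(n)$.

What is known about those numbers comes mostly from computing them.
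The growth series is rational for hyperbolic groups (the argument is
Cannon's \cite{C}), for virtually abelian groups (Benson \cite{Ben})
and for the Heisenberg group (Duchin and Shapiro \cite{DS}). Parry
found irrational algebraic examples in \cite{P}, and Stoll found
transcendental nilpotent examples in \cite{Sto}.

A series is \emph{$\N$-rational} if it counts the words of some regular
language by length. This is stronger than being rational with
nonnegative integer coefficients. Bagnoud and Bodart observed in
\cite{BB} that no group was known whose growth series is rational but
not $\N$-rational. Since an $\N$-rational series cannot oscillate
aperiodically at its full exponential rate, one may ask whether the
growth of a group can do so. We show that it can, and that the
oscillation may be chosen freely.

\begin{prop}\label{main}
There is $\omega_0$ with the following property. For every real
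$\omega\ge\omega_0$ and every integer $k\ge0$ there is a nonzero
polynomial $P$, with coefficients in $\Z[1/\omega]$, such that every
integer sequence
\[
f(n)=P(n)\omega^n+O(n^k\omega^n)
\]
agrees, for all large $n$, with the growth function of some finitely
generated group.
\end{prop}

In particular, every power series with integer coefficients and
positive radius of convergence differs from some growth series by a
rational function with a single pole. Suitable choices of $f$ give the
following.

\begin{prop}\label{series}
There are finitely generated groups whose growth series are,
respectively,
\begin{itemize}
\item rational but not $\N$-rational,
\item D-finite but not algebraic,
\item of radius of convergence less than $1$, with the circle of
convergence as a natural boundary, and
\item rational, with growth rate any given Perron number
$\omega\ge\omega_0$.
\end{itemize}
\end{prop}

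Our groups are built from infinite presentations and come with
particular generating sets. We do not know whether the first example
can be finitely presented.

The examples are central extensions. Assigning central values freely
to infinitely many relators is a device that goes back to Hall
\cite{H}. We use it to control the gaps that a ball leaves in the
cosets of a central copy of $\Z$. A gap of length about $2n$ closes at
radius $n$, but it can be produced by a relator of length $O(\log n)$.
It therefore affects a polynomially small fraction of the ball, rather
than an exponentially small one.

Section~\ref{prel} introduces a family of small cancellation groups
and records what we need about them. We then prove
Proposition~\ref{main} in Section~\ref{pm} and
Proposition~\ref{series} in Section~\ref{ps}.

\section{Preliminaries}\label{prel}
Let $q\ge2$ and $m_0\ge2^{17}$ be integers. Let $X$ consist of
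\emph{markers} $c_1,\dots,c_{256}$ and further letters
$a_1,\dots,a_q$. For each $l$, divide the positive words of length $l$
in the $a_i$ into classes $U_{l,0},\dots,U_{l,255}$. We distribute as
evenly as possible both the words that contain $a_q$ and those that do
not. Let $W$ be the set of words
\[
w=c_1uc_2u\dots c_{256}ua_1^r\qquad(u\in U_{l,r})
\]
whose length $|w|=256(l+1)+r$ is at least $m_0$, and put
\[
K=K(q,m_0)=\langle\,X\mid w^2,\ w\in W\,\rangle.
\]
For every $m\ge m_0$, at least $q^{m/256-11}\ge q^{m/300}$ words of
$W$ have length $m$ and contain $a_q$. If $q\ge3$, at least one has
length $m$ and does not contain $a_q$.

A subword of the cyclic word $w^2$ with three markers contains some
$c_iuc_{i+1}$ with $i\le255$. It therefore determines $w$ and its own
position modulo $|w|$. So a piece of $w^2$ has length at most
$3l+257<|w^2|/100$, and the presentation satisfies $C'(1/100)$. Let
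$F$ be the free group on $X$ and $R$ the kernel of $F\to K$. We use
three standard facts about $C'(1/6)$ presentations.

\begin{prop}\label{sc}
The presentation of $K$ has the following properties.
\begin{itemize}
\item The group $R/[F,R]$ is free abelian, with the relators as a basis.
\item In a reduced van Kampen diagram, every cell is an embedded disc,
and two cells that meet do so in a single vertex or a single arc.
\item If two geodesics form an embedded loop, a reduced diagram for it
is a row of one or more cells. Each cell has an edge on each of the two
geodesics, and consecutive cells share an edge.
\end{itemize}
\end{prop}

The first follows from asphericity; see \cite[\S13 and
Theorem~31.1]{O}. The second follows from Greendlinger's lemma
\cite[Chapter~V]{LS}, applied to a subdiagram enclosed by one or two
cells. The third is Strebel's classification of bigons \cite{Str}.

We identify $R/[F,R]$ with the free abelian group $\Z W$, so that the
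class $[w^2]$ is $w$. For $\alpha=\sum\alpha_ww$ we put
$\|\alpha\|=\sum|\alpha_w|\,|w|$.

\begin{lem}\label{diagram}
Let $u$ and $u'$ be words of length at most $j$ representing
$\gamma\in K$, and let $\alpha=[uu'^{-1}]$. Suppose that
$\alpha_w\ne0$, and put $m=|w|$ and $e=j-m$. Then
\begin{itemize}
\item $|u|+|u'|\ge2m$, with equality only if $uu'^{-1}$ is a cyclic
permutation of $w^{\pm2}$,
\item $\|\alpha\|\le m+2e$, and
\item $\gamma=svs'$, where $|s|,|s'|\le3e$ and $v$ is a subword of
$w^{\pm2}$ with $m-8e\le|v|\le m$.
\end{itemize}
\end{lem}

\begin{proof}
Take a reduced diagram with boundary label $uu'^{-1}$. The signed count
of its cells is $\alpha$, so some cell $\Pi$ is labelled $w^{\pm2}$.
Let $T$ be the total perimeter of the other cells, $I$ the number of
edges lying on two cells and $E$ the number lying on none.

The adjacency graph of the cells is planar and simple, so it can be
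oriented with all outdegrees at most $5$. Reverse the edges leaving
$\Pi$. Every interior arc is then charged to a cell other than $\Pi$,
and no cell is charged more than $6$ times. Hence $I\le6T/100$ and
\[
2m+2e\ge|u|+|u'|=2m+T-2I+2E\ge2m+\tfrac{88}{100}(T+E).
\]
This gives the first assertion. It also gives $T+E\le3e$, and hence the
second, because $\|\alpha\|\le m+T/2$.

At most $3e$ edges lie off $\partial\Pi$. So the endpoints of $u$ are
joined in the diagram by a path $svs'$, where $|s|,|s'|\le3e$ and $v$
is an arc of $\partial\Pi$ of length at most $m$. The boundary winds
once about $\Pi$. Hence $svs'$ and one of $u$, $u'$ form a loop with
nonzero winding number about $\Pi$. This loop uses every edge
separating $\Pi$ from the exterior, and there are at least
$2m-I\ge2m-e$ of these. Thus $m+e+|v|+6e\ge2m-e$.
\end{proof}

\begin{rk}
Let $u$ be a cyclic permutation of $w\in W$. Then $u$ and $u\inv$
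represent the same element of $K$, and $[u^2]=w$. If $u'$ also
represents this element, then one of $[uu'^{-1}]$ and $[u\inv u'^{-1}]$
has nonzero $w$-coordinate. By the first assertion of the lemma, $u$
and $u\inv$ are geodesic and are the only geodesic words for this
element. In particular, distinct such words $u$ represent distinct
elements.
\end{rk}

\section{Proof of Proposition~\ref{main}}\label{pm}
We make two central extensions. The first, by $\Z$, approximates $f$
with an exponentially small relative error. The second, by $\Z/2$,
removes that error.

For the first we use $K=K(2,m_0)$. There are at most $517^j$ words of
length at most $j$ in its generators and their inverses. A function
$\phi\colon W\to\Z$ extends linearly to $\Z W$ and defines a group
\[
K_\phi=\langle\,X,z\mid z\text{ is central},\ w^2=z^{\phi(w)}\text{ for }w\in W\,\rangle.
\]
By Proposition~\ref{sc}, $z$ has infinite order.

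\begin{defin}
Choose a geodesic word $u_\gamma$ for each $\gamma\in K$. For
$j\ge|\gamma|$, let $A(\gamma,j)\subset\Z W$ be the set of classes
$[uu_\gamma\inv]$, where $u$ ranges over the words of length at most
$j$ representing $\gamma$. For a finite set $Z\subset\Z$, let
$\gap_g(Z)$ be the number of pairs of consecutive elements of $Z$ that
differ by $g$. Given $\omega>517$, the \emph{gap measure} of $\phi$ is
\[
\nu_\phi(g)=\sum_{j\ge0}\omega^{-j}\sum_{|\gamma|\le j}\gap_g\bigl(\phi(A(\gamma,j))\bigr)
\qquad(g=1,2,\dots).
\]
\end{defin}

Its total mass is at most $\sum_j(517/\omega)^j$. We will show that it
can be prescribed, even in the presence of a small error depending on
$\phi$.

\begin{prop}\label{gaps}
For every sufficiently large $\omega$ there is an integer $b\ge1$ such
that, for every $\Lambda\ge2$, there are $m_0$ and $\eps>0$ with the
following property. Let $\tau$ be a real sequence with
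\[
2\eps\le g^{b+2}\tau(g)\le\Lambda\eps\qquad(g\ge1).
\]
Let a real sequence $\pi_\phi$ be given for each $\phi\colon W\to\Z$,
with $\pi_0=0$. Suppose that
\[
|\pi_\phi(g)-\pi_{\phi'}(g)|\le\omega^{-m}g^{-b-3}
\]
whenever $\phi$ and $\phi'$ agree on all words shorter than $m$. Then
$\nu_\phi+\pi_\phi=\tau$ for some $\phi$.
\end{prop}

For the second extension, fix $q=2^{10000}$ and $\lambda=q^3$. Write
$Q_d=\{-1,0,1\}^d\subset\Z^d$.

\begin{prop}\label{exact}
There is a group $M$ with a symmetric generating set $Y$,
$|Y|\le40q^2$, and for each $d\ge1$ there are integers $n_1$ and
$h_n=O(n^d\lambda^n)$, with the following property. Let $H$ be
generated by a central subgroup $\Z^d$ and a finite symmetric set
$S\ni1$. Let $\beta$ be the growth function of $M\times H$ with respect
to $(Y\cup S)Q_d$. Let $s_n$ be integers with $|s_n|\le q^{n/400}$ for
all $n$ and $s_n=0$ for $n<n_1$. Then
\[
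2\beta(n)+h_n+s_n
\]
is the growth function of a central extension of $M\times H$ by $\Z/2$,
with respect to a set of lifts of these generators.
\end{prop}

The proofs of these two propositions come later in the section. First
we use Proposition~\ref{exact} to obtain the growth rate $\omega$.

Let $\mathcal J$ be the family of extensions obtained with $d=1$,
$H=\Z$ and $S=\{1\}$, and let $J_0$ be the one with all $s_n=0$. The
group $M$ and each $J\in\mathcal J$ have at most $\lambda/100$
generators. Their growth series are therefore analytic, and within
$1/99$ of $1$, on the disc $|t|\le1/\lambda$.

\begin{lem}\label{rate}
Let $\omega$ be sufficiently large. Then the set of numbers
$\Sigma_J(1/\omega)$, $J\in\mathcal J$, contains an interval.
Moreover, there is a finitely generated group $\Gamma$ with
$\sigma_\Gamma(n)=C_\Gamma\omega^n+O(\lambda^n)$ and $C_\Gamma>0$.
\end{lem}

\begin{proof}
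Put $m_1=\lfloor\sqrt\omega\rfloor$. For $n\ge m_1$, every integer
$s_n$ with $|s_n|\le\omega$ is allowed. Expansion in base $\omega$
shows that $\sum_{n\ge m_1}s_n\omega^{-n}$ takes every value of modulus
less than $\omega^{1-m_1}$. Since
\[
\Sigma_J(t)=\Sigma_{J_0}(t)+(1-t)\sum_ns_nt^n,
\]
the number $1/\Sigma_J(1/\omega)$ takes every value within
$\omega^{-m_1}$ of $1/\Sigma_{J_0}(1/\omega)$. This proves the first
assertion.

Let $r$ be the least integer with
$r/(\omega+1)\ge1/\Sigma_{J_0}(1/\omega)$, so that $r\ge9\omega/10$.
Put
\[
T_m(t)=\frac{t^m(1-t)}{(1+t)(1-t^m)}.
\]
Then $\omega^{-m}/2\le T_m(1/\omega)\le\omega^{-m}$. A greedy choice
gives integers $0\le i_m\le2\omega$ with
\[
0\le\frac r{\omega+1}-\frac1{\Sigma_{J_0}(1/\omega)}-\sum_{m=2}^{m_1}i_mT_m(1/\omega)<\omega^{-m_1}.
\]
Form a Coxeter group on $r$ generators in which $i_m$ pairs have
product of order $m$, for $2\le m\le m_1$, and all other pairs have
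product of infinite order. As $\sum i_m\le2\omega^{3/2}$, the pairs of
finite order can be taken to form a bipartite graph. No three
generators then generate a finite group.

Let $\Gamma$ be the free product of this group with $J\in\mathcal J$.
Steinberg's formula and the formula for free products (see
\cite[Chapter~17]{D} and \cite[Chapter~VI]{dlH}) give
\[
\frac1{\Sigma_\Gamma(t)}=\frac1{\Sigma_J(t)}-\frac{rt}{1+t}+\sum_{m=2}^{m_1}i_mT_m(t).
\]
Choose $J$ so that this vanishes at $1/\omega$. On $|t|=1/\lambda$ the
middle term has modulus at least $\omega/(2\lambda)$, while the other
terms total at most $2+4\omega/\lambda^2$. By Rouch\'e's theorem, the
only singularity of $\Sigma_\Gamma$ in $|t|\le1/\lambda$ is a simple
pole at $1/\omega$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main} assuming Propositions~\ref{gaps} and~\ref{exact}]
Put $\theta=1/2400$. Let $\omega$ be large enough for
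Proposition~\ref{gaps} and Lemma~\ref{rate}, and so large that
$517(\lambda/\omega)^\theta\le1/2$. Take $b$ from
Proposition~\ref{gaps} and put $d=k+b+4$.

For a function $\psi$ on the nonnegative integers, write
\[
\nabla\psi(g)=2\psi(g)-\psi(g-1)-\psi(g+1)\qquad(g\ge1).
\]
Let $\psi_0(0)=0$ and $\psi_0(x)=2-x^{-b}$ for $x\ge1$. There is
$\Lambda_0\ge1$, depending only on $b$, with
$\Lambda_0\inv\le g^{b+2}\nabla\psi_0(g)\le\Lambda_0$. Take $m_0$ and
$\eps$ from Proposition~\ref{gaps} with $\Lambda=4\Lambda_0^2+1$. This
fixes $K$, and we put $c=\sum_j\beta_K(j)\omega^{-j}$.

Let $\Gamma'=\Gamma\times M\times J$, where $\Gamma$ comes from
Lemma~\ref{rate} and $J\in\mathcal J$. We give it the union of the
three generating sets. Then
\begin{equation}\label{base}
\sigma_{\Gamma'}(n)=C\omega^n+O(\lambda^n),\qquad
C=C_\Gamma\Sigma_M(1/\omega)\Sigma_J(1/\omega).
\end{equation}
Since $\Z[1/\omega]$ is dense in $\R$, Lemma~\ref{rate} lets us choose
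$J$ with $Cc\in\Z[1/\omega]$. Choose also
$\eta\in[3\Lambda_0\eps,4\Lambda_0\eps]$ with $C\eta\in\Z[1/\omega]$.
From now on $x$ stands for $2n+1$ wherever both letters occur. Our
polynomial is
\[
P(n)=2Cx^{d-1}\bigl(cx+\eta\psi_0(x)\bigr).
\]

Let $f$ be as in the statement. For $\phi\colon W\to\Z$, consider
$K_\phi\times\Z^{d-1}\times\Gamma'$ and its central subgroup
$\Z^d=\langle z\rangle\times\Z^{d-1}$. As generators take the products
$s\mu$, where $\mu\in Q_d$ and $s$ is trivial, a letter of $X^{\pm1}$
or a generator of $\Gamma'$. This is a group $M\times H$ as in
Proposition~\ref{exact}. Let $\beta_\phi$ be its growth function.

A product of $n$ generators is a word of length at most $n$ in the
letters $s$, multiplied by an arbitrary element of $[-n,n]^d$. Hence
\[
\beta_\phi(n)=x^{d-1}\sum_{j=0}^n\sigma_{\Gamma'}(n-j)V_\phi(j,x),
\qquad
V_\phi(j,x)=\sum_{|\gamma|\le j}\bigl|\phi(A(\gamma,j))+[-n,n]\bigr|,
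\]
where the intervals are intervals of integers. We have
$V_\phi(j,x)\le517^jx$. By Lemma~\ref{diagram}, $V_\phi(j,x)$ depends
only on the values of $\phi$ on words of length at most $j$.

Every nonempty finite $Z\subset\Z$ satisfies
$|Z+[-n,n]|=x+\sum_g\gap_g(Z)\min(g,x)$. Therefore
\[
\sum_{j\ge0}\omega^{-j}V_\phi(j,x)=cx+\Phi_\phi(x),
\qquad\text{where}\quad
\Phi_\phi(x)=\sum_g\nu_\phi(g)\min(g,x).
\]
The last formula defines $\Phi_\phi$ at all nonnegative integers, and
$\nabla\Phi_\phi=\nu_\phi$. Put
\[
E_\phi(x)=\frac1{C\omega^n}\sum_{j\le(1-\theta)n}
\bigl(\sigma_{\Gamma'}(n-j)-C\omega^{n-j}\bigr)V_\phi(j,x).
\]
By \eqref{base}, the terms with $j>(1-\theta)n$ contribute
$O(n^{d+1}\lambda^{\theta n}517^n)$ to the error in the next formula.
As $517<q^{1/800}=\lambda^\theta$, we obtain
\begin{equation}\label{approx}
\beta_\phi(n)=Cx^{d-1}\omega^n\bigl(cx+\Phi_\phi(x)+E_\phi(x)\bigr)+o(q^{n/400}).
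\end{equation}
The $j$th term of $E_\phi(x)$ is
$O(x\,517^j\omega^{-j}(\lambda/\omega)^{n-j})=O(x2^{-n}\omega^{-j})$.
So $E_0(x)=O(x2^{-n})$. Moreover, if $\phi$ and $\phi'$ agree on words
shorter than $m$, then
\begin{equation}\label{lip}
E_\phi(x)-E_{\phi'}(x)=O(x2^{-n}\omega^{-m}),
\end{equation}
with a constant independent of $\phi$, $\phi'$ and $m$.

Let $x_0$ be large. For odd $x\ge x_0$ put
\[
\xi(x)=\frac{f(n)-h_n-P(n)\omega^n}{2Cx^{d-1}\omega^n}-E_0(x),
\qquad
D_\phi(x)=E_\phi(x)-E_0(x),
\]
and let both functions vanish elsewhere. Our choice of $d$ gives
$\xi(x)=O(x^{-b-3})$. Together with \eqref{lip}, this shows that
\[
\tau=\nabla(\eta\psi_0+\xi)\qquad\text{and}\qquad\pi_\phi=\nabla D_\phi
\]
satisfy the hypotheses of Proposition~\ref{gaps} once $x_0$ is large
enough. Let $\phi$ be the function it provides.

Then $\Phi_\phi+D_\phi-\eta\psi_0-\xi$ is annihilated by $\nabla$, so it
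is affine. It vanishes at $0$, and it is $o(x)$ because $\nu_\phi$ has
finite mass. Hence it is identically zero. Substituting in
\eqref{approx} gives
\[
2\beta_\phi(n)=f(n)-h_n+o(q^{n/400}).
\]
Finally, apply Proposition~\ref{exact} with
$s_n=f(n)-h_n-2\beta_\phi(n)$ for all large $n$, and $s_n=0$ otherwise.
\end{proof}

We turn to Proposition~\ref{gaps}, so $K=K(2,m_0)$ again. The point is
that giving a relator the value $\ell$ mostly just creates gaps of
length $\ell$.

\begin{defin}
A pair $(\gamma,j)$ \emph{involves} $w\in W$ if some element of
$A(\gamma,j)$ has nonzero $w$-coordinate. It is \emph{simple} if, in
addition, $A(\gamma,j)$ is $\{0,w\}$ or $\{0,-w\}$. The \emph{weight}
$\kappa(w)$ is the sum of $\omega^{-j}$ over the simple pairs
involving $w$.
\end{defin}

\begin{lem}\label{count}
Put $B=9\cdot517^6$, and let $w\in W$ have length $m$.
\begin{itemize}
\item A pair $(\gamma,m+e)$ can involve $w$ only if $e\ge0$, and for
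each $e$ at most $2mB^e$ pairs do so.
\item For such a pair, every element of $A(\gamma,m+e)$ has the form
$iw+\alpha$, with $i\in\{-1,0,1\}$ and $\|\alpha\|\le4e$. Also
$|A(\gamma,m+e)|\le3B^e$.
\item Such a pair is simple if $e<m_0/4$.
\item If $\omega\ge2B$, then $m\omega^{-m}\le\kappa(w)\le4m\omega^{-m}$.
\end{itemize}
\end{lem}

\begin{proof}
Lemma~\ref{diagram} gives $e\ge0$ and leaves at most
$2m(8e+1)517^{6e}$ choices for $\gamma$. This is the first assertion.

The same lemma shows that an element of $A(\gamma,m+e)$ with nonzero
$w$-coordinate is $\pm w+\alpha$ with $\|\alpha\|\le2e$. Fix one such
element $\alpha'$. If $\alpha''\in A(\gamma,m+e)$ has zero
$w$-coordinate, apply the lemma to $\alpha'$ and to $\alpha'-\alpha''$
to get $\|\alpha''\|\le4e$. An element $\alpha\in\Z W$ can be encoded
as a word of length $\|\alpha\|$ by concatenating its terms. So at most
$517^{4e}$ elements have norm at most $4e$, which completes the second
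assertion.

If $e<m_0/4$, then $A(\gamma,m+e)\subset\{0,w,-w\}$. Both signs cannot
occur, because $\|2w\|>m+2e$. This is the third assertion.

By the remark after Lemma~\ref{diagram}, the $m$ cyclic permutations of
$w$ give $m$ pairs involving $w$ with $e=0$. This gives the lower bound
for $\kappa(w)$, and the first assertion gives the upper bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gaps}]
Assume that $\omega\ge512B^2$. Put $\rho=2^{-1/600}\omega$ and choose
$b$ with $\rho^{2/b}<\omega/\rho$. Given $m_0$, put
\[
\eps=\rho^{-m_0},\qquad N_m=\rho^{(m-m_0)/b}.
\]
Thus $\rho^{-m}=\eps N_m^{-b}$ and $N_m\le2^m$. Below, $\delta$ denotes
various quantities that depend only on $\omega$, $b$, $\Lambda$ and
$m_0$, and that tend to $0$ as $m_0\to\infty$.

We define $\phi$ on the words of length $m$ by induction on $m$, using
values in $[0,N_m]$. Let $\phi_m$ agree with $\phi$ on words of length
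at most $m$ and vanish on longer ones. Put
$r_m=\tau-\nu_{\phi_m}-\pi_{\phi_m}$. We will arrange that
\begin{align}
|r_m(g)-\rho^{-m}g^{-2}|&\le\tfrac12\rho^{-m}g^{-2}&&\text{for }g\le N_m,\label{low}\\
|r_m(g)-\tau(g)|&\le\eps N_mg^{-b-3}&&\text{for }g>N_m.\label{high}
\end{align}
Both hold for $m=m_0-1$, since then $r_m=\tau$ and $N_m<1$.

Suppose that they hold for $m-1$. Then every positive integer
$\ell\le N_m$ satisfies
\[
\rho^{-m}\ell^{-2}\le r_{m-1}(\ell)\le2\Lambda\rho^{1-m}\ell^{-2}.
\]
For $\ell\le N_{m-1}$ this follows from \eqref{low}. For the other
$\ell$ it follows from \eqref{high}, which gives
$\eps\le\ell^{b+2}r_{m-1}(\ell)\le2\Lambda\eps$.

Take each $\ell\le N_m$ in turn. Give the value $\ell$ to unused words
of length $m$, one at a time, for as long as their total weight
$y(\ell)$ stays at most $r_{m-1}(\ell)-\rho^{-m}\ell^{-2}$. Since each
weight is at least $\omega^{-m}$, the number of words used is at most
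\[
\omega^m\sum_\ell y(\ell)\le4\Lambda\rho\,2^{m/600}.
\]
For large $m_0$ this is less than $2^{m/300}$, so we never run out.
Give the remaining words of length $m$ the value $0$, and put
$y(\ell)=0$ for $\ell>N_m$. For $\ell\le N_m$, our choice of $b$ gives
\begin{equation}\label{round}
0\le r_{m-1}(\ell)-y(\ell)-\rho^{-m}\ell^{-2}\le4m\omega^{-m}\le\delta\rho^{-m}\ell^{-2}.
\end{equation}

The simple pairs contribute exactly $y$ to
$\nu_{\phi_m}-\nu_{\phi_{m-1}}$. Call the rest $y'$. It comes from pairs
$(\gamma,m+e)$ with $e\ge m_0/4$ that involve a word which has just
received a value $\ell\ne0$. Such a pair contributes at most
$3B^e\omega^{-m-e}$ to $|y'(g)|$.

Put $L=2\cdot16^e$. If $\|\alpha\|\le4e$, then $|\phi_m(\alpha)|$ and
$|\phi_{m-1}(\alpha)|$ are at most $\min(16^e,4eN_m)$. So, by
Lemma~\ref{count}, the pair contributes nothing unless
\[
g\le10eN_m\qquad\text{and}\qquad|g-i\ell|\le L\text{ for some }i\in\{0,1,2\}.
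\]
For fixed $g$, the sum of $\ell^{-2}$ over the $\ell$ satisfying the
second condition is at most $100L^2g^{-2}$. Indeed, this is clear if
$g\le2L$. Otherwise there are at most $6L$ such $\ell$, and each is at
least $g/4$.

The number of words given the value $\ell$ is at most
$y(\ell)\omega^m/m$, and each is involved in at most $2mB^e$ pairs with
a given $e$. Using $y(\ell)\le2\Lambda\rho^{1-m}\ell^{-2}$ and
$256B^2/\omega\le1/2$, we find
\begin{align*}
|y'(g)|&\le4800\Lambda\rho^{1-m}g^{-2}
\sum_{\substack{e\ge m_0/4\\10eN_m\ge g}}2^{-e}\\
&\le\delta\rho^{-m}g^{-2}\min\bigl(1,(N_m/g)^{b+1}\bigr).
\end{align*}
The last step uses the convergence of $\sum_e(10e)^{b+1}2^{-e}$. Since
$\rho<\omega$ and $N_m\ge1$, the same bound holds for
$|\pi_{\phi_m}(g)-\pi_{\phi_{m-1}}(g)|$.

Together with \eqref{round}, these bounds give \eqref{low} for large
$m_0$. For $g>N_m$ they give
\[
|r_m(g)-r_{m-1}(g)|\le\delta\eps N_mg^{-b-3}\le\eps(N_m-N_{m-1})g^{-b-3}
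\]
as soon as $\delta\le1-\rho^{-1/b}$. This yields \eqref{high}, and the
induction goes through.

By \eqref{low}, $r_m(g)\to0$ for each $g$. By hypothesis,
$\pi_{\phi_m}\to\pi_\phi$ pointwise. The same holds for $\nu$, because
the terms with $j\le m$ in $\nu_{\phi_m}$ and $\nu_\phi$ coincide.
Hence $\nu_\phi+\pi_\phi=\tau$.
\end{proof}

Only Proposition~\ref{exact} is left. For its proof, $X$, $W$ and $K$
refer to $K(q,2^{17})$ with $q=2^{10000}$. We arrange that the central
value of a relator $w^2$ affects the growth function at radius $|w|$
and at no other radius.

\begin{defin}
A word is \emph{plain} if it or its inverse is a positive word in which
$c_1$ occurs nowhere after the first position. An element of $K$ is
\emph{plain} if all of its geodesic words are plain.
\end{defin}

A word is plain exactly when all of its two-letter subwords are. By the
remark after Lemma~\ref{diagram}, the words of $W$ represent distinct
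plain elements.

\begin{lem}\label{unique}
A plain element with more than one geodesic word is represented by a
word of $W$.
\end{lem}

\begin{proof}
Two distinct geodesic words have subwords $u$ and $u'$ that form an
embedded loop. Fill it with a row of cells as in Proposition~\ref{sc},
and direct each edge according to its label. The relators are positive
words, so the boundary of every cell is a directed cycle. Each cell has
an edge on each of $u$ and $u'$. Hence one of these words, say $u$, is
positive and the other is negative.

All the cells are then directed in the same rotational sense. Two such
cells cannot share an edge, so there is only one. Thus $u$ is a cyclic
permutation of some $w\in W$, and $u'=u\inv$. If $u$ were a proper
subword of its geodesic, replacing it by $u\inv$ would give a geodesic
with letters of both signs. So $u$ is the whole word, and since it is
plain, $u=w$.
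\end{proof}

For each reduced word $v$ of length $2$ that is not plain, take a new
letter $p_v$ and put $p'_v=p_v\inv v$. Let $M$ be the free product of
$K$ with the free group on the $p_v$. Let $Y$ consist of $X$, the
$p_v$, the $p'_v$ and all their inverses. Then $|Y|\le40q^2$.

\begin{lem}\label{plain}
Elements of $K$ have the same length in $M$ as in $K$. An element of
$M$ has all of its geodesic words in the letters $X^{\pm1}$ if and only
if it is a plain element of $K$.
\end{lem}

\begin{proof}
Sending $p_v$ and $p'_v$ to the first and second letters of $v$ defines
a retraction $M\to K$ taking letters to letters. This proves the first
assertion. If an element of $K$ is not plain, then one of its geodesics
contains some $v$, which may be replaced by $p_vp'_v$.

Conversely, suppose that a geodesic word for $\gamma\in K$ uses a new
letter. By the normal form theorem for free products, it has a subword
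$y_1uy_2$ with the following properties. The word $u$ is in
$X^{\pm1}$, the letters $y_1$ and $y_2$ are new, and the two symbols
$p_v^{\pm1}$ that they contain cancel against each other.

If the first symbol is $p_v\inv$, then $y_1uy_2$ is trivial, which is
impossible in a geodesic. If it is $p_v$, then $u$ is trivial, hence
empty, and $y_1y_2=(p_vp'_v)^{\pm1}$. Applying the retraction gives a
geodesic for $\gamma$ containing $v^{\pm1}$, so $\gamma$ is not plain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exact}]
Given $\chi\colon W\to\{0,1\}$, let $M_\chi$ be generated by $X$, the
$p_v$ and a central element $\zeta$, subject to $\zeta^2=1$ and
$w^2=\zeta^{\chi(w)}$. Killing the $p_v$ and using Proposition~\ref{sc}
shows that $\zeta\ne1$. So $M_\chi\times H$ is a central extension of
$M\times H$ by $\Z/2$.

Put $\mathbf1=(1,\dots,1)\in Q_d$. Call a generator $y\mu$ of
$M\times H$ \emph{bare} if $y\in X^{\pm1}$ and either $y\ne a_q^{\pm1}$
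or $\mu=\pm\mathbf1$. We generate $M_\chi\times H$ by the evident lift
$y\mu$ of each bare generator and by both lifts of every other
generator. In particular, $\zeta$ is a generator.

The ball of radius $n$ then has $2\beta(n)-u_n$ elements. Here $u_n$
counts the elements $g\in M\times H$ of length $n$ such that all
geodesic words for $g$ consist of bare generators and have the same
lift.

Such an element is $(\gamma,v)$, with $\gamma\in K$ and
$v\in[-n,n]^d$. We must have $|\gamma|=n$, since otherwise $g$ could be
spelled using a generator from $Q_d$, which is not bare. When
$|\gamma|=n$, the geodesics for $g$ are exactly the words
$(y_1\mu_1)\dots(y_n\mu_n)$ in which $y_1\dots y_n$ is a geodesic for
$\gamma$ in $M$ and $\sum\mu_i=v$. The possible values of any one
$\mu_i$ form a box, and this box lies in $\{\pm\mathbf1\}$ exactly when
$v=\pm n\mathbf1$. By Lemmas~\ref{unique} and~\ref{plain}, therefore,
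$g$ is counted by $u_n$ if and only if
\begin{itemize}
\item $\gamma$ is plain and has length $n$,
\item $v=\pm n\mathbf1$ if the geodesics for $\gamma$ contain
$a_q^{\pm1}$, and
\item $\gamma$ is not represented by a word $w\in W$ with $\chi(w)=1$.
\end{itemize}

Let $u_n^0$ be the value of $u_n$ when $\chi=0$. It depends only on $n$
and $d$, and it is at most $(2n+1)^d\lambda^n$. We have shown that the
growth function is
\[
2\beta(n)-u_n^0+2i_n+(2n+1)^di'_n.
\]
Here $i_n$ and $i'_n$ count the words $w\in W$ of length $n$ with
$\chi(w)=1$ that do and do not contain $a_q$, respectively.

For each large $n$ we may choose any $i_n$ between $0$ and $q^{n/300}$
and any $i'_n\in\{0,1\}$, and the choices for different $n$ are
independent. Since $(2n+1)^d$ is odd, the sum of the last two terms can
be any integer between $(2n+1)^d$ and $q^{n/300}$. It now suffices to
take $n_1$ large and to put $h_n=-u_n^0$ for $n<n_1$ and
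$h_n=\lfloor q^{n/300}/2\rfloor-u_n^0$ for $n\ge n_1$.
\end{proof}

Proposition~\ref{main} is now fully proved.

\section{Proof of Proposition~\ref{series}}\label{ps}
We need the following theorem of Berstel \cite{Ber}.

\begin{prop}\label{berstel}
If an $\N$-rational series has finite radius of convergence $r$, then
each of its poles of modulus $r$ is $r$ times a root of unity.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{series}]
Let $\omega\ge\max(\omega_0,16)$ be an integer divisible by $5$, and
take $P$ from Proposition~\ref{main} with $k=0$. Then $P(n)\omega^n$ is
an integer for large $n$. So for every integer sequence
$e_n=O(\omega^n)$ there is a group $G$ with
\[
\Sigma_G(t)=(1-t)\sum_ne_nt^n+\Theta(t),
\]
where $\Theta$ is a rational function whose only pole is $1/\omega$.

First take $e_n=\alpha^n+\bar\alpha^n$, where $\alpha=(3+4i)\omega/5$.
Then $\Sigma_G$ is rational, has radius of convergence $1/\omega$ and
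has a pole at $1/\alpha$. The number $(3+4i)/5$ has modulus $1$. It is
not an algebraic integer, so it is not a root of unity. By
Proposition~\ref{berstel}, $\Sigma_G$ is not $\N$-rational.

Next take $e_n=\binom{2n}{n}^2$. Its generating series is D-finite,
since $e_{n+1}/e_n$ is a rational function of $n$. It is not algebraic,
since $e_n\sim16^n/(\pi n)$ makes it diverge logarithmically at $1/16$.
Both properties pass to $\Sigma_G$.

For the third example, take $e_n=\omega^n$ when $n$ is a power of $2$,
and $e_n=0$ otherwise. Hadamard's gap theorem shows that
$|t|=1/\omega$ is a natural boundary.

Finally, let $\omega\ge\omega_0$ be a Perron number, that is, a real
algebraic integer larger than the moduli of its other conjugates. Take
$P$ from Proposition~\ref{main} with $k=0$. For large $n$ we have
$P(n)\omega^n\in\Z[\omega]$, so its trace $f(n)$ from
$\mathbb Q(\omega)$ to $\mathbb Q$ is an integer. Moreover,
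$f(n)=P(n)\omega^n+o(\omega^n)$, and $f$ satisfies a linear recurrence
with constant coefficients. A group whose growth function is eventually
$f$ thus has rational growth series and growth rate $\omega$.
\end{proof}

\end{document}
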